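\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\frako}{\mathfrak{o}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
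\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Symp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\FM}{\operatorname{FM}}
\newcommand{\zxz}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}
\newcommand{\kzxz}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4\end{smallmatrix}\right)}
\newcommand{\onealpha}{\left[\begin{smallmatrix} 1 \\ \alpha\end{smallmatrix}\right]}

\begin{document}

\title[Formal Siegel modular forms along two boundary components]
{Formal Siegel modular forms along\\ two boundary components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Bruinier--Raum and Fan, a compatible family of formal Fourier-Jacobi series, indexed by all rational boundary components of a fixed positive degree, is a Siegel modular form. We prove that any two boundary components whose closures meet already force convergence, in every genus $n\geq 2$ and for every arithmetic group. If only invariance under the Jacobi groups is assumed, then a connected set of boundary components forces convergence exactly when the corresponding isotropic subspaces have zero intersection. At a common cusp it is enough to require compatibility up to an order linear in the weight, and this growth rate is optimal. The results hold over all totally real fields.
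\end{abstract}

\maketitle

\section{Introduction}

A holomorphic Siegel modular form $f$ of genus $n\geq 2$ and weight $k$ has a Fourier expansion $\sum_T a(T)q^T$, where $q^T=e(\tr T\tau)$ and $T$ runs through positive semidefinite quadratic forms on $\Q^n$. Every subspace $U\subset\Q^n$ provides a way of grouping its terms,
\begin{align}
\label{eq:intro}
f=\sum_t\phi_t,\qquad \phi_t=\sum_{T|_U=t}a(T)q^T .
\end{align}
This is the Fourier-Jacobi expansion along the boundary component attached to $U$. The $\phi_t$ are Jacobi forms of degree $n-\dim U$, and $\dim U$ is called the cogenus. A series of Jacobi forms as in \eqref{eq:intro} can also be written down formally, and one may ask which linear relations among the $a(T)$ make it converge.

For the full modular group the $\GL_n(\Z)$-symmetry of the coefficients suffices. This is due to Aoki \cite{Ao1} in genus $2$ and to Bruinier and Raum \cite{BR1} in general. For an arithmetic subgroup $\Gamma\subset\Symp_n(\Q)$, Bruinier and Raum \cite{BR2} introduced the space $\FM_k^{(n,l)}(\Gamma)$ of formal Siegel modular forms. Its elements are $\Gamma$-equivariant compatible families of formal Fourier-Jacobi series, one for \emph{every} rational boundary component of degree $n-l$. Their main theorem says that
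\begin{align}
\label{eq:BR}
M_k(\Gamma)\longrightarrow \FM_k^{(n,1)}(\Gamma)
\end{align}
is an isomorphism if the affine covering number of $\Gamma\backslash\HH_n$ is at most $n(n+1)/2-2$, a bound which they verify for $2\leq n\leq 4$. Fan \cite{Fa} removed this hypothesis, and proved a Lefschetz theorem for the union of all boundary strata of degree at most $m$, for each $m\geq 1$. Pollack \cite{Po1,Po2} proved adelic convergence theorems on many tube domains, again starting from data at all cusps.

Much less is known when the data are given on only a part of the boundary. Aoki, Ibukiyama, and Poor \cite{AIP} showed that a series of classical Jacobi forms which satisfies the paramodular involution condition of \cite{IPY} converges. This concerns genus $2$ and Jacobi forms for the full group $\SL_2(\Z)$. For general level, the case of data at a single cusp is raised as a question in \cite[Remark~1.5]{Po2}.

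In this paper we determine how much of the boundary is needed, and to which order. We identify rational boundary components with isotropic subspaces $U\subset\Q^{2n}$. Two of them are \emph{neighbors} if their closures meet, that is, if $U+U'$ is isotropic. A set of boundary components is \emph{connected} if any two of its members are joined by a chain of neighbors in the set. A \emph{Jacobi series} along $U$ is a formal sum of holomorphic Jacobi forms of a common weight and level. It is a \emph{formal Fourier-Jacobi series} for $\Gamma$ if it is invariant under the stabilizer $\Gamma_U$. A family of such series is \emph{compatible} if the series along any two neighbors have the same formal Fourier expansion at a common cusp. Precise definitions are in Section~\ref{sect:2}.

For a set $\calU$ of proper rational boundary components, let $\FM_k(\Gamma,\calU)$ be the space of compatible families $(f_U)_{U\in\calU}$ of formal Fourier-Jacobi series of weight $k$ for $\Gamma$. Let $\Gamma_\calU$ be the group generated by the $\Gamma_U$ with $U\in\calU$.

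\begin{theorem}
\label{thm:two}
Let $n\geq2$, let $\Gamma$ be any arithmetic subgroup, and let $\calU$ be a connected set of at least two proper rational boundary components, of arbitrary degrees. Then $\Gamma_\calU$ has finite index in $\Gamma$, and the natural map
\[
M_k(\Gamma_\calU)\longrightarrow\FM_k(\Gamma,\calU)
\]
is an isomorphism.
\end{theorem}

Taking for $\calU$ all components of a given positive degree, one recovers the isomorphism \eqref{eq:BR} in every genus (Corollary~\ref{cor:BR}). At the other extreme, $\calU$ may consist of one boundary curve and one of its cusps. A single component is not enough, and $\Gamma_\calU$ cannot in general be replaced by $\Gamma$.

The theorem follows from a finer statement, in which no invariance beyond that under the Jacobi groups is assumed.

\begin{theorem}
\label{thm:int}
Let $\calU$ be a non-empty connected set of rational boundary components of positive degree, and put $A=\bigcap_{U\in\calU}U$. Every compatible family $(f_U)_{U\in\calU}$ of Jacobi series of weight $k$ and of arbitrary levels is obtained by expanding a unique Jacobi series along $A$. In particular, if $A=0$, then the family converges to a Siegel modular form for an arithmetic group.
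\end{theorem}

If $A\neq0$, there are divergent families, so the criterion is sharp. Applied to the $n$ coordinate hyperplanes of $\Q^n$, Theorem~\ref{thm:int} is an analogue of Hartogs' theorem: \emph{a formal Fourier series which is a series of Jacobi forms of degree one with respect to each diagonal variable $\tau_{ii}$ separately is a Siegel modular form.}

Our third result shows that only an initial segment of the compatibility conditions matters. Let $U_1,\dots,U_r$ be proper subspaces of $\Q^n$ with zero intersection. We choose the basis of $\Q^n$ such that each coordinate hyperplane contains one of the $U_j$, which is always possible. Let $\Gamma^J_U$ be the pointwise stabilizer of $U$ in $\Gamma$. The groups $\Gamma^J_{U_j}$ generate a subgroup $\Gamma'$ of finite index in $\Gamma$.

\begin{theorem}
\label{thm:trunc}
There is a constant $C$, depending only on $\Gamma$ and the $U_j$, such that the following holds for all $k\geq 0$ and all $M\geq C(k+1)$. Let $f_j$ be Jacobi series along $U_j$ of weight $k$ and level $\Gamma^J_{U_j}$ whose Fourier coefficients have a common value $a(T)$ whenever $\tr T\leq M$. Then there is a unique form in $M_k(\Gamma')$ whose Fourier coefficients for $\tr T\leq M$ are the $a(T)$.
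\end{theorem}

The linear dependence on $k$ is optimal. The constant $C$ comes from a compactness argument, and we do not obtain a value for it. We prove all three theorems more generally for Hilbert-Siegel modular forms of parallel weight over any totally real field.

The main step is Proposition~\ref{prop:sturm}. It says that a Jacobi form of degree one and matrix index $S$ is controlled, up to a subexponential factor, by its Fourier coefficients of order at most $o(\tr S)+O(k+1)$ \emph{at one cusp}. The idea of proving convergence by iterating a quantitative Sturm bound is due to Pollack \cite{Po1,Po2}, whose bounds involve all cusps. That the vanishing order of a classical Jacobi form is sublinear in the index was discovered by Aoki \cite{Ao2}, and this is the starting point of \cite{AIP}. Our proof takes a different route. A sequence of counterexamples gives a plurisubharmonic limit on a Kuga variety, and Liouville's theorem together with the ergodicity of the monodromy determines this limit. For this we work along the leaves of the Betti foliation, see e.g.~\cite{CGHX}. The argument is related in spirit to the rigidity of currents along foliations of tori described in \cite[Section~1.2]{SSV}.

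Section~\ref{sect:2} sets up the formal series. The estimates for Fourier coefficients are proved in Section~\ref{sect:3}. In Section~\ref{sect:4} we deduce the three theorems, give examples showing that they are sharp, and discuss involution conditions.

\section{Formal Fourier-Jacobi series}
\label{sect:2}

This section fixes the notation and records two facts about Jacobi groups.

\subsection{Boundary components}

Let $n\geq2$, and let $K$ be a totally real field with ring of integers $\frako$. Put $K_\R=K\otimes\R$ and $K_\C=K\otimes\C$, and write $\Tr,\Nm:K_\C\to\C$ for the sum and the product of the components. For a square matrix $B$ over $K_\C$ we put $\tr B=\sum_i\Tr B_{ii}$ and $B[u]={}^tuBu$. Inequalities over $K_\R$ are meant in every component. The group $\Symp_n(K_\R)$ acts on functions on
$\HH_n=\{\tau\in\Sym_n(K_\C)\mid \Im\tau>0\}$ by
\[
(f|_kg)(\tau)=\Nm\det(c\tau+d)^{-k}f(g\tau),\qquad g=\kzxz{a}{b}{c}{d}.
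\]
Weights $k$ are non-negative integers, and we often drop them from the notation. A subgroup $\Gamma\subset\Symp_n(K)$ is arithmetic if it is commensurable with $\Symp_n(\frako)$. The space of holomorphic functions invariant under $\Gamma$ in weight $k$ is denoted by $M_k(\Gamma)$. We put $e(x)=e^{2\pi ix}$, $q^T=e(\tr T\tau)$, and
\[
\bm(u)=\zxz{u}{0}{0}{{}^tu^{-1}},\qquad \bn(b)=\zxz{1}{b}{0}{1},\qquad \bar\bn(b)=\zxz{1}{0}{b}{1}.
\]
Thus $q^T|_k\bm(u)=\Nm\det(u)^kq^{T[u]}$.

Let $\Symp_n(K)$ act on column vectors in $K^{2n}$, with standard basis $e_1,\dots,e_{2n}$ and symplectic form $\langle x,y\rangle={}^tx\kzxz{0}{1}{-1}{0}y$. Rational boundary components correspond to isotropic subspaces $U\subset K^{2n}$. The degree of $U$ is $n-\dim U$, and $U=0$ corresponds to $\HH_n$. The standard cusp is $L=\langle e_1,\dots,e_n\rangle=K^n$, and we view $T\in\Sym_n(K)$ as a quadratic form on $L$. Let $H_i\subset L$ be the hyperplane on which the $i$-th coordinate vanishes.

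We write $J_U$ for the pointwise stabilizer of $U$ in $\Symp_n(K)$. A subgroup of $J_U$ is called arithmetic if it is commensurable with $J_U\cap\Symp_n(\frako)$. As in the introduction, $\Gamma_U$ is the stabilizer of $U$ in $\Gamma$, and $\Gamma_U^J=\Gamma\cap J_U$. For $v\in K^{2n}$ and $s\in K_\R$, let $z_{v,s}$ be the transvection $x\mapsto x+s\langle v,x\rangle v$. If $v\in L$, then $z_{v,s}=\bn(sv\,{}^tv)$.

\subsection{Jacobi series}

\begin{definition}
\label{def:jac}
Let $U$ be isotropic, let $J\subset J_U$ be arithmetic, and let $t:U\to K$ be a quadratic form. A \emph{Jacobi form along $U$} of weight $k$, index $t$, and level $J$ is a holomorphic function $\phi$ on $\HH_n$ such that
\begin{itemize}
\item[(a)] $\phi|z_{v,s}=e(\Tr(s\,t(v)))\,\phi$ for all $v\in U$ and $s\in K_\R$;
\item[(b)] $\phi|_k\gamma=\phi$ for all $\gamma\in J$;
\item[(c)] for every $g\in\Symp_n(K)$ with $U\subset gL$, the Fourier expansion $\phi|_kg=\sum c_g(T)q^T$ is supported on $T\geq0$.
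\end{itemize}
A \emph{Jacobi series along $U$} is a formal sum $f=\sum_t\phi_t$ of Jacobi forms $\phi_t$ of index $t$, all of the same weight and level. It is a \emph{formal Fourier-Jacobi series for $\Gamma$} if $\phi_t|_k\gamma=\phi_{t\circ\gamma}$ for all $t$ and all $\gamma\in\Gamma_U$.
\end{definition}

For $K=\Q$ the last notion is that of \cite[Definition~3.1]{BR2}, together with the usual requirement (c) of holomorphy at the cusps. This requirement is a restriction only in degree one (Lemma~\ref{lem:koecher}), and it always holds for the formal Siegel modular forms of \cite{BR2} (see Corollary~\ref{cor:BR}). There are no non-zero Jacobi forms of negative weight and positive degree, so nothing is lost by assuming $k\geq0$.

A Jacobi series along $0$ is a modular form, and a Jacobi series along $L$ is a formal Fourier series. If $f$ is a Jacobi series along $U$ and $g\in\Symp_n(K)$, then the termwise translate $f|g$ is a Jacobi series along $g^{-1}U$. If $U\subset L$, then the Fourier expansion of $\phi_t$ involves only those $T\geq0$ which satisfy $T|_U=t$ and lie in a lattice depending only on the level. The number of $T\geq0$ in this lattice with $\tr T\leq X$ grows polynomially in $X$.

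Let $U\subset U'$ be isotropic, and let $f=\sum\phi_t$ be a Jacobi series along $U$ of level $J$. The $z_{v,s}$ with $v\in U'$ generate a vector group which commutes with $J_{U'}$ and meets $J$ in a lattice. Expanding each $\phi_t$ into characters of this group, we obtain a Jacobi series along $U'$ of level $J\cap J_{U'}$. We say that it is \emph{induced} by $f$. Induction is injective and transitive, and it commutes with translation by $\Symp_n(K)$. The series induced along a Lagrangian is the formal Fourier expansion at that cusp.

Jacobi series along neighbors $U$ and $U'$ are called \emph{compatible} if they induce the same series along $U+U'$. By injectivity and transitivity, it is equivalent to require this along any one isotropic subspace containing $U+U'$.

\subsection{Two lemmas on Jacobi groups}

The first lemma is the Koecher principle.

\begin{lemma}
\label{lem:koecher}
If $\dim U\leq n-2$ and $t\geq0$, then (a) and (b) in Definition~\ref{def:jac} imply (c).
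\end{lemma}

\begin{proof}
We may assume that $g=1$. Suppose that $c(T)\neq0$ and that $T[v]$ is negative at some real place for some $v\in L$. Choose a row vector $\ell\neq0$ which annihilates $U+Kv$. After rescaling $v$ by an element of $K$ we have $\Tr(T[v]\,\ell\,{}^t\ell)<0$. Put $u_s=1+sv\ell$. For all multiples $s$ of a suitable positive integer we have $\bm(u_s)\in J$, and therefore $c(T[u_s])=c(T)$. But $\tr T[u_s]\to-\infty$ as $s\to\infty$, which contradicts the convergence of the Fourier series at $\tau=i1_n$.
\end{proof}

Consider any non-empty family of proper subspaces of $L$, whose intersection $A$ has codimension $m$ in $L$. Their annihilators span the annihilator of $A$. Hence, after a change of basis of $L$,
\begin{align}
\label{eq:adapted}
A=H_1\cap\dots\cap H_m,\ \text{ and each of $H_1,\dots,H_m$ contains a member of the family.}
\end{align}

\begin{lemma}
\label{lem:gen}
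For each member $U$ of such a family let an arithmetic subgroup of $J_U$ be given. Then the group generated by these subgroups contains an arithmetic subgroup of $J_A$.
\end{lemma}

\begin{proof}
By \eqref{eq:adapted} we may assume that the family is $H_1,\dots,H_m$, and also that $m\geq2$. The group $J_A$ is the semidirect product of $\Symp_m(K)$ and a unipotent group. With the matrix units $E_{ab}$, its root elements are
\[
\bn(s(E_{ab}+E_{ba})),\qquad \bm(1+sE_{ai})\quad(a\neq i),\qquad \bar\bn(s(E_{ij}+E_{ji})),
\]
where $a,b\leq n$ and $i,j\leq m$. Apart from those of the third kind with $i\neq j$, each of them lies in some $J_{H_i}$. These elements therefore belong to our group for all $s\in N\frako$, where $N$ is a suitable positive integer. Conjugating $\bar\bn(2sE_{ii})$ by $\bm(1+NE_{ij})$ gives
\[
\bar\bn\big(2s(E_{ii}-N(E_{ij}+E_{ji})+N^2E_{jj})\big).
\]
So the group contains all root elements with $s\in2N^2\frako$. For $m\geq2$, the root elements of $\Symp_m$ with parameters in a non-zero ideal generate a subgroup of finite index in $\Symp_m(\frako)$, see \cite{Ti} and also \cite{Ve}. The remaining root elements generate an arithmetic subgroup of the unipotent factor. The assertion follows.
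\end{proof}

\section{Growth of Fourier coefficients}
\label{sect:3}

\subsection{Jacobi forms of degree one}

We fix an arithmetic subgroup $J\subset J_{H_1}$ and consider Jacobi forms along $H_1$ of level $J$, letting weight and index vary. Write
\[
\tau=\zxz{w}{{}^tz}{z}{\tau_2},\qquad T=\zxz{T_{11}}{{}^tr}{r}{S},\qquad y=\Im w,
\]
with $w\in\HH_1$ and $z\in K_\C^{n-1}$. A Jacobi form $\sum c(T)q^T$ of index $S$ has the shape $\phi(w,z)e(\tr S\tau_2)$, and we denote it simply by $\phi$. We also use real coordinates $x=(\alpha,\beta)\in(K_\R^{n-1})^2$, defined by $z=w\alpha+\beta$. For fixed $x$ the function
\begin{align}
\label{eq:leaf}
\phi_x(w)=\phi(w,w\alpha+\beta)\,e(\Tr(wS[\alpha]))
=\sum_Tc(T)\,e(2\Tr{}^tr\beta)\,e\big(\Tr(w\,T\onealpha)\big)
\end{align}
is holomorphic in $w$, and all exponents $T\onealpha$ are non-negative. Put
\[
\|\phi\|(w,z)=|\phi_x(w)|=|\phi(w,z)|\exp\big(-2\pi\Tr(S[\Im z]/y)\big).
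\]

We embed $\SL_2(K)$ in $J_{H_1}$ by its action on $e_1$ and $e_{n+1}$. The Schur complement of $y$ in $\Im\tau$ is invariant under $J_{H_1}$. This gives the familiar formula
\begin{align}
\label{eq:norm}
\|\phi|_kg\|(w,z)=|\Nm(cw+d)|^{-k}\,\|\phi\|\Big(gw,\frac{z}{cw+d}\Big),\qquad g=\kzxz{a}{b}{c}{d}\in\SL_2(K).
\end{align}
It also shows that $\|\phi\|$ is periodic in $x$ with respect to $\Lambda=(N\frako^{n-1})^2$, where the positive integer $N$ depends only on $J$. Put $\TT=(K_\R^{n-1})^2/\Lambda$ and $\Delta=J\cap\SL_2(\frako)$. In the coordinates $(w,x)$ the transformation in \eqref{eq:norm} is
\[
(w,\alpha,\beta)\mapsto(gw,\;d\alpha-c\beta,\;a\beta-b\alpha).
\]
In particular, $\Delta$ acts on the compact torus $\TT$ by automorphisms.

\begin{lemma}
\label{lem:max}
(i) Every $\Delta$-invariant plurisubharmonic function on $\HH_1$ which is bounded above is constant.

(ii) There is a compact set $\Omega\subset\HH_1$ with the following property. Let $B(\phi)$ be the maximum of $\|\phi\|$ on $\Omega\times\TT$. For every compact $\Omega'\subset\HH_1$ there is a $b\geq1$ such that
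\[
\max_{\Omega'\times\TT}\|\phi\|\leq b^kB(\phi)
\]
for all Jacobi forms $\phi$ of level $J$, of any weight $k$ and any index.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_h\in\SL_2(K)$ represent the cusps of $\Delta$. By reduction theory, the complement of $\bigcup_i\Delta g_i\{\Nm y>1\}$ and the sets $g_i\{\Nm y=1\}$ have compact image in $\Delta\backslash\HH_1$. Choose $\Omega$ such that they are covered by the $\Delta$-translates of its interior.

Every point with $\Nm y\geq1$ lies on a half-plane $\{\xi+\zeta y_0\mid\zeta\in\C,\ \Im\zeta\geq1\}$, where $\xi,y_0\in K_\R$, $y_0>0$, and $\Nm y_0=1$. Its boundary line is contained in $\{\Nm y=1\}$. By the Phragm\'en-Lindel\"of principle, a subharmonic function which is bounded above on the half-plane is bounded by its supremum on this line. Applying this to the translates by the $g_i$ of a function as in (i), we see that the function attains its supremum on $\Omega$. Hence it is constant.

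For (ii), the function $\rho(w)=(\Nm y)^{k/2}\max_z\|\phi\|(w,z)$ is $\Delta$-invariant. By condition (c) and \eqref{eq:leaf}, each of the functions $(\phi|g_i)_x$ is bounded on each of the above half-planes. The same principle and \eqref{eq:norm} give
\[
\rho(g_iw)\leq(\Nm y)^{k/2}\max_\Omega\rho\qquad\text{for }\Nm y\geq1.
\]
Now $\Omega'$ is covered by $\Delta\Omega$ and finitely many of the open sets $\gamma g_i\{\Nm y>1\}$ with $\gamma\in\Delta$. The finitely many functions $\Nm\Im(g_i^{-1}\gamma^{-1}w)$ are bounded on $\Omega'$, and $(\Nm y)^{\pm1}$ is bounded on $\Omega\cup\Omega'$. This proves (ii).
\end{proof}

We will use that the sum of a plurisubharmonic and a continuous function is, at every point, the limit of its averages over small balls. Identities and inequalities between such functions therefore hold everywhere once they hold almost everywhere.

\begin{lemma}
\label{lem:rigid}
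Let $S\in\Sym_{n-1}(K_\R)$, and let $p\not\equiv-\infty$ be plurisubharmonic on $\HH_1\times K_\C^{n-1}$. If
\[
u(w,z)=p(w,z)-2\pi\Tr(S[\Im z]/y)
\]
is bounded above and invariant under $\Delta$ and $\Lambda$, then $u$ is constant.
\end{lemma}

\begin{proof}
In the coordinates $(w,x)$ we have $u=p(w,w\alpha+\beta)-2\pi\Tr(yS[\alpha])$, and the last term is pluriharmonic in $w$. Thus $\psi=e^u$ is bounded and upper semicontinuous on $\HH_1\times\TT$, and for each $x$ both $\psi$ and $\psi^2$ are plurisubharmonic in $w$. The integral
\[
I(w)=\int_\TT\psi(w,x)^2\,dx
\]
is upper semicontinuous by Fatou's lemma, and it inherits the sub-mean value property. It is also bounded and $\Delta$-invariant. By Lemma~\ref{lem:max}(i) it is a constant $I$.

Let $D$ be a relatively compact Euclidean ball in $\HH_1$ with center $w_0$, and let $\psi_D(x)$ be the average of $\psi(\cdot,x)$ over $D$. Since $0\leq\psi(w_0,x)\leq\psi_D(x)$, we find
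\[
\frac1{\operatorname{vol}D}\int_D\int_\TT\big(\psi(w,x)-\psi_D(x)\big)^2\,dx\,dw=I-\int_\TT\psi_D(x)^2\,dx\leq I-I(w_0)=0.
\]
So $\psi=\psi_D$ almost everywhere on $D\times\TT$. As $\HH_1$ is connected, there is a $\psi_0\in L^2(\TT)$ with $\psi(w,x)=\psi_0(x)$ almost everywhere. It is invariant under $\Delta$.

The group $\Delta$ contains a non-trivial upper and a non-trivial lower triangular unipotent matrix. Every non-trivial character of $\TT$ is moved by one of these, and therefore has an infinite orbit. The Fourier coefficients of $\psi_0$ are square summable and constant on orbits. Hence $\psi_0$ is constant, and so is $u$.
\end{proof}

\subsection{A Sturm estimate at one cusp}

We need the following compactness theorem, see \cite[Theorems 3.2.12, 3.2.13 and Section 4.1]{Ho}. Let $(p_\nu)$ be a sequence of plurisubharmonic functions on a domain which is locally uniformly bounded above and does not tend to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $p\not\equiv-\infty$, and along this subsequence
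\begin{align}
\label{eq:hartogs}
\limsup_\nu\max_\calK(p_\nu-h)\leq\max_\calK(p-h)
\end{align}
for every compact set $\calK$ and every continuous function $h$ on $\calK$.

\begin{proposition}
\label{prop:sturm}
For every $\eps>0$ there is a $C>0$ with the following property. Let $\phi=\sum c(T)q^T$ be a Jacobi form along $H_1$ of level $J$, weight $k$, and index $S\geq0$, and put $\lambda=\eps\tr S+C(k+1)$. Then for all $T$ we have
\[
|c(T)|\leq e^{\lambda+\eps\Tr T_{11}}\max_{\Tr T'_{11}\leq\lambda}|c(T')|.
\]
\end{proposition}

\begin{proof}
1. Let $\eta$ be a positive real number. We compute $c(T)$ by integrating over a period domain on which $y=\eta$ and $z$ is real. There $|\phi|=\|\phi\|$, so that Lemma~\ref{lem:max}(ii) gives
\begin{align}
\label{eq:cauchy}
|c(T)|\leq b_\eta^k\,e^{2\pi\eta\Tr T_{11}}B(\phi)
\end{align}
with $b_\eta\geq1$ independent of $\phi$. It suffices to find a $C$ such that always
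\begin{align}
\label{eq:claim}
B(\phi)\leq e^{\lambda/2}\max_{\Tr T'_{11}\leq\lambda}|c(T')|.
\end{align}
Indeed, \eqref{eq:claim} remains true if $C$ is increased. We may then take $\eta=\eps/2\pi$ and $C\geq2\log b_\eta$.

Suppose that for every positive integer $\nu$ the estimate \eqref{eq:claim} with $C=\nu$ fails for some $\phi_\nu$. Denote the associated data by $k_\nu$, $S_\nu$, $\lambda_\nu$, $c_\nu(T)$, and normalize $B(\phi_\nu)=1$. Then
\begin{align}
\label{eq:small}
|c_\nu(T)|\leq e^{-\lambda_\nu/2}\qquad\text{for }\Tr T_{11}\leq\lambda_\nu.
\end{align}
Moreover, $\lambda_\nu\to\infty$, $k_\nu/\lambda_\nu\to0$, and $\tr S_\nu\leq\lambda_\nu/\eps$. Passing to a subsequence, we may assume that $S_\nu/\lambda_\nu$ converges to some $S\in\Sym_{n-1}(K_\R)$.

2. Put $p_\nu=\lambda_\nu^{-1}\log|\phi_\nu|$ and $u_\nu=\lambda_\nu^{-1}\log\|\phi_\nu\|$. The $p_\nu$ are plurisubharmonic, and $p_\nu-u_\nu$ converges locally uniformly to $h=2\pi\Tr(S[\Im z]/y)$. By Lemma~\ref{lem:max}(ii) we have $u_\nu\leq o(1)$ uniformly on compact sets. On the other hand, $\max_\calK u_\nu=0$ for a fixed compact set $\calK$ which maps onto $\Omega\times\TT$. After passing to a further subsequence, $p_\nu$ therefore converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $p$, and $u_\nu$ converges to $u=p-h\leq0$. By \eqref{eq:hartogs} we have $\max_\calK u=0$.

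The $u_\nu$ are invariant under $\Lambda$. By \eqref{eq:norm} they are invariant under any given element of $\Delta$ up to a locally uniform error $O(k_\nu/\lambda_\nu)$. Hence $u$ is invariant under both groups, and Lemma~\ref{lem:rigid} shows that $u=0$. Thus
\begin{align}
\label{eq:tozero}
u_\nu\to0\quad\text{in }L^1_{\mathrm{loc}}.
\end{align}

3. Consider the non-empty open set on which $y>1$ and ${}^t\alpha\alpha<\eps/8\pi$. There we have $2\pi\Tr S_\nu[\alpha]\leq\lambda_\nu/4$. For $T\geq0$ with lower right block $S_\nu$, the parallelogram law gives $T\onealpha\geq T_{11}/2-S_\nu[\alpha]$. Hence \eqref{eq:leaf} implies that on this set
\[
\|\phi_\nu\|\leq e^{\lambda_\nu/4}\sum_T|c_\nu(T)|e^{-\pi\Tr T_{11}}.
\]
Let $b=b_{1/2\pi}$. Each summand is at most $b^{k_\nu}e^{-\lambda_\nu/2}e^{-\Tr T_{11}}$. This follows from \eqref{eq:small} if $\Tr T_{11}\leq\lambda_\nu$, and from \eqref{eq:cauchy} otherwise. The $T$ which occur are semidefinite, lie in a fixed lattice, and satisfy $\tr T\leq\Tr T_{11}+\lambda_\nu/\eps$. So $\sum_Te^{-\Tr T_{11}}$ is bounded by a polynomial in $\lambda_\nu$. It follows that $u_\nu\leq-1/4+o(1)$ uniformly on our open set, contradicting \eqref{eq:tozero}.
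\end{proof}

\subsection{Combining several directions}

Maxima of absolute values over the empty set are understood to be $0$.

\begin{proposition}
\label{prop:growth}
Let $1\leq m\leq n$ and $A=H_1\cap\dots\cap H_m$, and fix arithmetic subgroups $J_i\subset J_{H_i}$ for $i\leq m$. There is a constant $C_0$, and for every $\eps>0$ a constant $C_\eps$, with the following property. Let $0\leq M\leq\infty$, and let $f_i$ be Jacobi series along $H_i$ of weight $k$ and level $J_i$ whose Fourier coefficients have a common value $a(T)$ whenever $\tr T\leq M$. Let $t\in\Sym_{n-m}(K)$ be a semidefinite form on $A$, and put $\kappa=k+1+\tr t$. Then
\[
|a(T)|\leq e^{\eps\tr T+C_\eps\kappa}\max\big\{|a(T')|\;\big|\;T'|_A=t,\ \tr T'\leq\min(M,C_0\kappa)\big\}
\]
for all $T$ with $T|_A=t$ and $\tr T\leq M$.
\end{proposition}

\begin{proof}
Let $\mu(X)$ be the maximum of $|a(T)|$ over all $T$ with $T|_A=t$ and $\tr T\leq\min(M,X)$. For $0<\delta\leq1/8n$, let $C(\delta)$ be a constant for which Proposition~\ref{prop:sturm}, with $\delta$ in place of $\eps$, holds for each of the pairs $(H_i,J_i)$. Put
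\[
X_\delta=(2+C(\delta)/\delta)\kappa,\qquad\theta=1-\frac1{4n}.
\]

Let $T\geq0$ with $T|_A=t$ and $X_\delta<X\leq M$, where $X=\tr T$. Since $\tr t\leq X/2$, there is an $i\leq m$ with $\Tr T_{ii}\geq X/2n$. We apply Proposition~\ref{prop:sturm} to the term of $f_i$ of index $S=T|_{H_i}$. Here
\[
\lambda=\delta\tr S+C(\delta)(k+1)\leq2\delta X,\qquad \tr S+\lambda\leq\Big(1-\frac1{2n}\Big)X+2\delta X\leq\theta X.
\]
Consequently $|a(T)|\leq e^{3\delta X}\mu(\theta X)$. This shows that
\[
\mu(X)\leq\max\big(\mu(X_\delta),\,e^{3\delta X}\mu(\theta X)\big)
\]
for every $X\geq0$. Iterating and summing the geometric series, we obtain
\[
\mu(X)\leq e^{12n\delta X}\mu(X_\delta).
\]
Define $C_0$ by $C_0\kappa=X_{1/8n}$. Using the last inequality first for $\delta$ and then for $1/8n$, we get $\mu(X)\leq e^{12n\delta X+3X_\delta/2}\mu(C_0\kappa)$. It remains to choose $\delta\leq\eps/12n$.
\end{proof}

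\begin{corollary}
\label{cor:single}
Let $U\subsetneq L$, and let $J\subset J_U$ be arithmetic. Fix a basis $(v_j)$ of $U$ and put $|t|=\sum_j\Tr t(v_j)$. There are constants $C'_0$ and $C'_\eps$, for $\eps>0$, such that every Jacobi form $\sum c(T)q^T$ along $U$ of level $J$, weight $k$, and index $t\geq0$ satisfies
\[
|c(T)|\leq e^{\eps\tr T+C'_\eps\kappa}\max_{\tr T'\leq C'_0\kappa}|c(T')|,\qquad\kappa=k+1+|t|.
\]
\end{corollary}

\begin{proof}
A change of basis of $L$ changes the traces of semidefinite forms by bounded factors, and it multiplies all Fourier coefficients by a common factor. We may thus assume that the basis of $U$ is $e_{m+1},\dots,e_n$. Now apply Proposition~\ref{prop:growth} with $M=\infty$ to the series induced along $H_1,\dots,H_m$.
\end{proof}

\section{Modularity of formal series}
\label{sect:4}

\subsection{Intersections of boundary components}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
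Uniqueness holds because induction is injective.

1. Suppose first that $\calU$ consists of two distinct neighbors $U$ and $U'$. After a translation we may assume that both are contained in $L$ and that \eqref{eq:adapted} holds. Then $m\geq2$. Let $\sum a(T)q^T$ be the common formal Fourier expansion of $f_U$ and $f_{U'}$. For each $i\leq m$, one of these two series induces a Jacobi series $f_i$ along $H_i$ with this expansion, say of level $J_i$. By Proposition~\ref{prop:growth} with $M=\infty$, for fixed $t$ and every $\eps>0$ the coefficients of
\[
\phi_t=\sum_{T|_A=t}a(T)q^T
\]
are $O(e^{\eps\tr T})$. Hence $\phi_t$ converges normally on $\HH_n$.

For each $i$, the function $\phi_t$ is the sum of those terms of $f_i$ whose index restricts to $t$ on $A$. So it is invariant under all $J_i$. By Lemma~\ref{lem:gen} it is invariant under an arithmetic subgroup of $J_A$ which is independent of $t$. It satisfies (a) by construction and (c) by Lemma~\ref{lem:koecher}. Thus $\sum_t\phi_t$ is a Jacobi series along $A$. It has the same formal Fourier expansion as $f_U$ and $f_{U'}$, and therefore induces both.

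2. In general, call a non-empty finite set $\calU_0\subset\calU$ good if the $f_U$ with $U\in\calU_0$ are induced by a single Jacobi series $f$ along $A_0=\bigcap_{U\in\calU_0}U$. Singletons are good. Let $\calU_0$ be good, and let $U'\in\calU$ be a neighbor of some $U\in\calU_0$. Then $f$ and $f_{U'}$ induce the same series along the isotropic subspace $U+U'\supset A_0+U'$, so they are compatible. By step 1, or trivially if $A_0=U'$, the set $\calU_0\cup\{U'\}$ is good.

Since $\calU$ is connected, every finite subset is contained in a good set. Fix a finite subset with intersection $A$. All good sets containing it give rise to the same series along $A$, by uniqueness. This series induces every $f_U$.
\end{proof}

\subsection{Two boundary components}

\begin{lemma}
\label{lem:stable}
Let $0\neq V\subset L$. The only subspaces of $L$ which are stable under $\Gamma_V\cap\Gamma_L$ are $0$, $V$, and $L$.
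\end{lemma}

\begin{proof}
Let $A$ be stable. Let $v\in L$, and let $\ell$ be a row vector with $\ell v=0$. If $v\in V$ or $\ell V=0$, then a positive power of $\bm(1+v\ell)$ lies in $\Gamma_V\cap\Gamma_L$, so that $\ell A\neq0$ implies $v\in A$.

If $A$ contains some $x\notin V$, it follows that $A$ contains every $v$ with $x\notin V+Kv$. Together with $x$ these vectors span $L$. If instead $A\subset V$ and $0\neq x\in A$, then $A$ contains every $v\in V\setminus Kx$, so that $A=V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Choose distinct neighbors $U,U'\in\calU$. We may assume that both lie in $L$ and that $U\neq L$. Let $\Theta\subset\Gamma_\calU$ be the group generated by $\Gamma_U\cap\Gamma_L$ and $\Gamma_{U'}\cap\Gamma_L$. The subspace $A=\bigcap_{\delta\in\Theta}\delta U$ is stable under $\Theta$. By Lemma~\ref{lem:stable} it belongs to both $\{0,U,L\}$ and $\{0,U',L\}$. Since $A\subset U$, we get $A=0$. The group $\Gamma_\calU$ contains $\Gamma^J_{\delta U}$ for every $\delta\in\Theta$, so it has finite index in $\Gamma$ by Lemma~\ref{lem:gen}.

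The map in the theorem is injective. To prove surjectivity, let $(f_V)_{V\in\calU}\in\FM_k(\Gamma,\calU)$. The common formal Fourier expansion of $f_U$ and $f_{U'}$ at $L$ is invariant under $\Theta$. Hence the Jacobi series $f_U|\delta^{-1}$ along the subspaces $\delta U$, for $\delta\in\Theta$, all have this expansion and form a compatible family. By Theorem~\ref{thm:int} there is a modular form $G$, for some arithmetic group, which induces $f_U$.

If $G$ induces $f_V$ and $V'\in\calU$ is a neighbor of $V$, then $G$ and $f_{V'}$ induce the same series along $V+V'$. So $G$ induces $f_{V'}$. By connectedness $G$ induces the whole family. Finally, for $\gamma\in\Gamma_V$ both $G|\gamma$ and $G$ induce $f_V$. Hence $G\in M_k(\Gamma_\calU)$.
\end{proof}

In particular, we obtain a new proof of the following result of \cite{BR2} and \cite{Fa}.

\begin{corollary}
\label{cor:BR}
Let $K=\Q$ and $1\leq l<n$. Then $M_k(\Gamma)\to\FM_k^{(n,l)}(\Gamma)$ is an isomorphism for every arithmetic subgroup $\Gamma$.
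\end{corollary}

\begin{proof}
Any two Lagrangians are joined by a chain of Lagrangians in which consecutive members meet in dimension $n-1$. Therefore the set $\calU$ of all isotropic subspaces of dimension $l$ is connected. Let $(f_U)$ be a formal Siegel modular form in the sense of \cite[Definition~3.5]{BR2}. All its indices are semidefinite. By compatibility, a form $T$ which occurs in the expansion at a Lagrangian is semidefinite on every $l$-dimensional subspace, and so $T\geq0$. Thus condition (c) holds, and by Theorem~\ref{thm:two} the family is induced by a modular form $G$. The equivariance $f_U|\gamma=f_{\gamma^{-1}U}$ gives $G|\gamma=G$ for all $\gamma\in\Gamma$.
\end{proof}

\subsection{Truncated series}

Let $(k_\nu)$ be a sequence of weights. We call a sequence $(r_\nu)$ of holomorphic functions on $\HH_n$ \emph{negligible} if $R^{k_\nu}r_\nu\to0$ locally uniformly for every $R\geq1$. In this case $(r_\nu|_{k_\nu}g)$ is negligible for every fixed $g\in\Symp_n(K)$. The next proposition says that almost modular functions are close to modular forms, uniformly in the weight.

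\begin{proposition}
\label{prop:stab}
Let $\Gamma$ be arithmetic, and let $p_\nu$ be holomorphic functions on $\HH_n$ such that $(p_\nu|_{k_\nu}\gamma-p_\nu)$ is negligible for every $\gamma\in\Gamma$. Then there are $G_\nu\in M_{k_\nu}(\Gamma)$ such that $(p_\nu-G_\nu)$ is negligible.
\end{proposition}

\begin{proof}
We use Cartan's Theorem B and the Fr\'echet topology on sections of coherent analytic sheaves, in which the sections of a coherent subsheaf form a closed subspace \cite[Chapters IV, V]{GR}. By the open mapping theorem, null sequences lift to null sequences along continuous linear surjections of Fr\'echet spaces.

1. It suffices to treat a normal subgroup of finite index, since we can afterwards average the $G_\nu$ over the quotient. So we assume that $\Gamma$ is neat. By the theory of Baily and Borel \cite{BB}, the ring $\calR=\bigoplus_kM_k(\Gamma)$ is a finitely generated normal domain, and $Z=\operatorname{Spec}\calR$ is the affine cone over the Satake compactification. We view $Z$ as a complex space. The manifold
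\[
Y=\Gamma\backslash(\HH_n\times\C^\times),\qquad\gamma(\tau,\zeta)=\big(\gamma\tau,\ \Nm\det(c\tau+d)^{-1}\zeta\big),
\]
is a Zariski open subset of $Z$. Its complement is the cone over the boundary and has codimension $n[K:\Q]\geq2$.

By prime avoidance there is a homogeneous system of parameters $x_1,\dots,x_D$ of $\calR$ such that $x_1$ and $x_2$ vanish on $Z\setminus Y$. It defines a finite map $\pi:Z\to\C^D$. Since $\calR$ is normal, it is a finite reflexive module over $P=\C[x_1,\dots,x_D]$. Dualizing a presentation of its dual, we obtain an exact sequence
\[
0\longrightarrow\calR\longrightarrow P^a\stackrel{\Phi}{\longrightarrow}P^b.
\]
For every open $V\subset\C^D$, its analytification identifies the Fr\'echet space $\calO(\pi^{-1}V)$ with the kernel of $\Phi$ on $\calO(V)^a$.

2. Put $\tilde p_\nu(\tau,\zeta)=p_\nu(\tau)\zeta^{k_\nu}$. By assumption, $\tilde p_\nu\circ\gamma-\tilde p_\nu\to0$ locally uniformly for each $\gamma\in\Gamma$. For $i=1,2$, the set $Z_i=\{x_i\neq0\}\subset Y$ is a Stein manifold. Cover it by countably many open sets over which the covering $\HH_n\times\C^\times\to Y$ has sections $\sigma_j$. Two such sections differ locally by an element of $\Gamma$. Hence the coboundaries of the \v Cech cochains $(\tilde p_\nu\circ\sigma_j)_j$ tend to $0$.

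By Theorem B, the coboundary map from holomorphic $0$-cochains to $1$-cocycles is surjective. We may therefore correct our cochains by a null sequence so that they glue. This gives $h_{\nu,i}\in\calO(Z_i)$ such that $\tilde p_\nu-h_{\nu,i}\to0$ locally uniformly on the preimage of $Z_i$ in $\HH_n\times\C^\times$. In particular, $h_{\nu,1}-h_{\nu,2}\to0$ on $Z_1\cap Z_2$.

3. We regard $h_{\nu,i}$ as a $\C^a$-valued holomorphic function on $\{x_i\neq0\}\subset\C^D$ which is annihilated by $\Phi$. Split the Laurent expansion of $h_{\nu,1}$ in $x_1$ as $h_{\nu,1}=h_\nu^++h_\nu^-$, where $h_\nu^+$ is entire and $h_\nu^-$ collects the negative powers. Since $h_{\nu,2}$ involves no negative powers of $x_1$, the function $h_\nu^-$ is also the polar part of $h_{\nu,1}-h_{\nu,2}$. By Cauchy's formula it tends to $0$ locally uniformly on $\{x_1x_2\neq0\}$.

Thus the entire functions $\Phi h_\nu^+=-\Phi h_\nu^-$ tend to $0$ on $\{x_1x_2\neq0\}$, and then on $\C^D$ by the maximum principle. By Theorem B, the image of $\Phi:\calO(\C^D)^a\to\calO(\C^D)^b$ is the space of sections of the image sheaf, so it is closed. Hence there is a null sequence $(r_\nu)$ in $\calO(\C^D)^a$ with $\Phi r_\nu=\Phi h_\nu^+$. Then $h_\nu=h_\nu^+-r_\nu$ belongs to $\calO(Z)$, and $h_\nu-h_{\nu,1}\to0$ on $Z_1\cap Z_2$.

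4. It follows that $\tilde p_\nu-h_\nu\to0$ locally uniformly on the complement of a hypersurface in $\HH_n\times\C^\times$. By the maximum principle this holds everywhere. Let $G_\nu(\tau)$ be the coefficient of $\zeta^{k_\nu}$ in the Laurent expansion of $h_\nu(\tau,\zeta)$. Then $G_\nu\in M_{k_\nu}(\Gamma)$, and Cauchy's estimate on $|\zeta|=R$ shows that $R^{k_\nu}(p_\nu-G_\nu)\to0$ locally uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
1. The group $\Gamma'$ is arithmetic by Lemma~\ref{lem:gen}. Let $V(k,M)$ be the finite dimensional space of all Fourier polynomials $p=\sum_{\tr T\leq M}a(T)q^T$ which arise from series $f_1,\dots,f_r$ as in the theorem. We apply Proposition~\ref{prop:growth} with $m=n$ to the series induced along the $H_i$. For $M\geq C_0(k+1)$ it gives
\begin{align}
\label{eq:poly}
|a(T)|\leq e^{\eps\tr T+C_\eps(k+1)}\,|p|_0,\qquad\text{where }|p|_0=\max_{\tr T\leq C_0(k+1)}|a(T)|.
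\end{align}
So $|\cdot|_0$ is a norm on $V(k,M)$. The same proposition with $M=\infty$ shows that the truncation map $M_k(\Gamma')\to V(k,M)$ is injective.

If the theorem is false, there are $k_\nu$ and $M_\nu$ with $M_\nu/(k_\nu+1)\to\infty$ for which truncation is not surjective. Choose $p_\nu\in V(k_\nu,M_\nu)$ which has norm $1$ and distance $1$ from the image.

2. Let $U$ be one of the $U_j$, and let $\gamma\in\Gamma_U^J$. We claim that $(p_\nu|\gamma-p_\nu)$ is negligible. Fix a compact set $\calK\subset\HH_n$, and choose $\eps>0$ such that $\Im\tau\geq\eps1_n$ on $\calK\cup\gamma\calK$. With the constants of Corollary~\ref{cor:single}, choose $\delta>0$ such that $2\delta C_0'\leq1$ and $2\delta C'_\eps\leq\eps$. We drop the index $\nu$, which we assume to be so large that $k+1\leq\delta M$.

Let $\sum_t\phi_t$ be a Jacobi series along $U$ of level $\Gamma_U^J$ with truncation $p$. The finite sum
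\[
h=\sum_{|t|\leq\delta M}\phi_t=\sum_Tc(T)q^T
\]
is invariant under $\gamma$. Each of its terms has $\kappa\leq2\delta M$. For $\tr T>M$, Corollary~\ref{cor:single} and \eqref{eq:poly} therefore yield
\[
|c(T)|\leq e^{\eps\tr T+\eps M}\max_{\tr T'\leq M}|a(T')|\leq e^{3\eps\tr T+C_\eps(k+1)}.
\]
For $\tr T\leq M$, the $T$-th coefficient of $p-h$ is $0$ if $t=T|_U$ satisfies $|t|\leq\delta M$, and it is $a(T)$ otherwise. In particular, it vanishes for $\tr T\leq\delta'M$, where $\delta'>0$ is independent of $\nu$. On $\calK\cup\gamma\calK$ we obtain
\[
|p-h|\leq e^{C_\eps(k+1)}\sum_{\tr T>\delta'M}e^{(3-2\pi)\eps\tr T}=O\big(e^{C_\eps(k+1)-\eps\delta'M}\big),
\]
where $T$ runs through the semidefinite elements of a fixed lattice. Since $h|\gamma=h$ and $M/(k+1)\to\infty$, the claim follows.

3. The elements $\gamma\in\Gamma$ for which $(p_\nu|\gamma-p_\nu)$ is negligible form a group. By step 2 it contains $\Gamma'$. Proposition~\ref{prop:stab} provides $G_\nu\in M_{k_\nu}(\Gamma')$ such that $(p_\nu-G_\nu)$ is negligible. We compute the Fourier coefficients of $p_\nu-G_\nu$ by integrating over a fixed compact period domain $\calK_0\subset\{\Im\tau=1_n\}$. Those with $\tr T\leq C_0(k_\nu+1)$ are bounded by
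\[
e^{2\pi C_0(k_\nu+1)}\max_{\calK_0}|p_\nu-G_\nu|,
\]
which tends to $0$. This contradicts the choice of the $p_\nu$.
\end{proof}

\subsection{Sharpness}

We give four examples concerning the hypotheses and conclusions of our theorems.

\emph{1. Non-zero intersection.} Let $0\neq A\subsetneq L$, and let $G=\sum_t\phi_t$ be the expansion along $A$ of a non-zero cusp form for $\Gamma$. The function $d(t)=\Nm\det t$, computed in a fixed basis of $A$, is invariant under $\Gamma_A$. It is unbounded on the set of $t$ with $\phi_t\neq0$. To see this, take $T>0$ in the support of $G$, a vector $v\in L\setminus A$, and a row vector $\ell$ with $\ell v=0$ and $\ell A\neq0$. Then $T[1+sv\ell]$ lies in the support for all multiples $s$ of some positive integer. The determinant of its restriction to $A$ is a quadratic polynomial in $s$ with totally positive leading coefficient.

Hence $\sum_t\rho(d(t))\phi_t$ is a divergent formal Fourier-Jacobi series for $\Gamma$ if the function $\rho$ grows fast enough. So one boundary component does not suffice in Theorem~\ref{thm:two}. The series induced along the subspaces $U\supset A$ show that $A=0$ is necessary for convergence in Theorem~\ref{thm:int}.

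\emph{2. The group $\Gamma_\calU$.} Let $K=\Q$, and let $\Gamma$ be the principal congruence subgroup of level $N\geq2$. Then $\gamma\mapsto N^{-1}\langle e_2,\gamma e_1\rangle$ defines a surjective homomorphism $\Gamma\to\Z/N\Z$. It is trivial on the stabilizers of $\Q e_1$, $\Q e_2$, and $L$. If $\calU$ consists of two of these subspaces, then $\Gamma_\calU\neq\Gamma$.

\emph{3. Holomorphy at the cusps.} Let $K=\Q$ and $\vartheta(\tau)=\sum_{x\in\Z^n}e(\tau[x]/2)$. Along any hyperplane of $L$, the term of index $0$ of $\vartheta$ is a genus one theta constant, which has no zeros on $\HH_1$. Inverting formally, we obtain expansions of $\vartheta^{-8}$ along all these hyperplanes. They satisfy (a) and (b), and they have a common Fourier expansion at $L$ supported on $T\geq0$. The same is true of $G\vartheta^{-8}$ for any modular form $G$. But $\vartheta$ has zeros on $\HH_n$, so for suitable $G$ of large weight this is not the expansion of a holomorphic function. Thus in degree one, condition (c) cannot be dropped or be imposed only at the common cusp.

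\emph{4. The order of truncation.} Let $G\neq0$ be a cusp form of weight $k_0$ for $\Gamma'$, and let $c>0$ be the least trace of a $T$ in its support. Then $G^j$ has weight $jk_0$ and no Fourier coefficient with $\tr T<cj$. So the bound $C(k+1)$ in Theorem~\ref{thm:trunc} cannot be replaced by one which is $o(k)$.

\subsection{Involution conditions}

Let $K=\Q$. In cogenus one, a single symmetry of the Fourier coefficients is enough for convergence.

\begin{corollary}
\label{cor:inv}
Let $f=\sum a(T)q^T$ be a Jacobi series of any level along a line $U\subset L$. Let $u=u_0/\sqrt N$, where $N$ is a positive integer and $u_0\in\GL_n(\Q)$ satisfies $u_0U\neq U$. Assume that there is a $\chi\in\C^\times$ such that $a(T[u])=\chi\,a(T)$ for all $T$. Then $f$ converges to a Siegel modular form for an arithmetic group.
\end{corollary}

\begin{proof}
The matrix $\sqrt N\,\bm(u)$ is a rational symplectic similitude. Hence conjugation by $\bm(u)$ preserves $\Symp_n(\Q)$ and the class of its arithmetic subgroups, and $f|_k\bm(u)$ is a Jacobi series along $u_0^{-1}U$. By assumption, a non-zero multiple of this series is compatible with $f$. Since $U\cap u_0^{-1}U=0$, Theorem~\ref{thm:int} applies.
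\end{proof}

For $n=2$, classical Jacobi forms of index divisible by $N$, and the paramodular Fricke involution, this is the convergence theorem of Aoki, Ibukiyama, and Poor \cite[Theorem~1.1]{AIP}. Corollary~\ref{cor:inv} extends it to every genus and to Jacobi forms of every level, and the symmetry need not be an involution.

\end{document}
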